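\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\rt}{\varnothing}

\begin{document}

\title[Reinforced jump process on a random regular graph]{Phase transition without an intermediate phase for the vertex-reinforced jump process on a random regular graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the phase diagram of the vertex-reinforced jump process, and hence of the horospherical field of the $\mathbb{H}^{2|2}$ sigma model, on a random $d$-regular graph with $n$ vertices. The only transition is at the critical parameter $\beta_c$ of the infinite $d$-regular tree. For $\beta\le\beta_c$ the limiting occupation measure is localized near the starting point. For every $\beta>\beta_c$ it gives mass of order $1/n$ to each vertex, in the sense of all moments, and its rescaled inverse participation ratios converge to constants given by the wired tree. In particular, the intermediate multifractal phase found on finite trees in \cite{PW23} does not exist on random regular graphs.
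\end{abstract}

\maketitle

\section{Introduction}

The vertex-reinforced jump process (VRJP) of \cite{DV02} is a random walk attracted to the vertices where it has already spent time. It has received much attention since \cite{ST15} identified its long-run occupation times with a marginal of the $\mathbb{H}^{2|2}$ sigma model, which was introduced in \cite{Zir91} as a simplified model of the Anderson transition. Localization at strong reinforcement was proved in \cite{DS10}, \cite{ST15} and \cite{ACK14}. At weak reinforcement, \cite{DSZ10} proved long-range order on lattices of dimension at least three, and \cite{ACK14} proved transience on non-amenable graphs. The critical point of the regular tree was computed in \cite{BS12}. Poudevigne and Wildemann \cite{PW23} discovered that on \emph{finite} regular trees the transient phase splits in two: just above the critical point, the occupation measure is delocalized but multifractal.

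Whether such an intermediate phase also occurs on random regular graphs, which look like trees but have no boundary, is a much debated question in the physics of the Anderson transition. Its existence was advocated in \cite{DAKS14}, while the supersymmetric approach predicts its absence, see \cite{FM91}, \cite{TMS16} and \cite{TM16}. In this paper we answer the question for the $\mathbb{H}^{2|2}$ model.

To state the result we need some notation. Let $G$ be a connected graph on a set $V$ of $n$ vertices, and let $\beta>0$. The VRJP $(X_t)_{t\ge0}$ jumps at time $t$ to a neighbour $y$ of its position at rate $\beta L_y(t)$, where
\[
L_y(t)=1+\int_0^t \mathbf 1_{\{X_s=y\}}\,ds .
\]
We write $P_x$ for its law when $X_0=x$, and $E_x$ for the expectation. By \cite{ST15} the occupation measure
\[
\mu(y)=\lim_{t\to\infty}L_y(t)/t,\qquad y\in V,
\]
exists almost surely, and $\log(\mu(\cdot)/\mu(x))$ is under $P_x$ the horospherical field of the $\mathbb{H}^{2|2}$ model at inverse temperature $\beta$, pinned at $x$. The rescaled inverse participation ratios of $\mu$ are
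\[
I_p=n^{p-1}\sum_{y\in V}\mu(y)^p,\qquad p\in\RR .
\]
Fix $d\ge3$, and let $\beta_c$ be the unique solution of
\begin{equation}\label{eq:betac}
(d-1)\,m(\beta)=1,\qquad\text{where }\ m(\beta)=\sqrt{\frac{\beta}{2\pi}}\int_\RR e^{-\beta(\cosh t-1)}\,dt .
\end{equation}
Let $\PP_{n,d}$ be the uniform law on simple $d$-regular graphs with $n$ vertices, $dn$ even. Such a graph is connected with probability tending to one.

\begin{theorem}\label{thm:main}
The occupation measure of the VRJP on a random $d$-regular graph has the following two phases.
\begin{itemize}
\item For $\beta>\beta_c$ there is a positive random variable $\psi$, with mean one and finite moments of all real orders, such that the following holds. For every $p\in\RR$ there is $C<\infty$ such that for every $\epsilon>0$,
\begin{gather}
\lim_{n\to\infty}\PP_{n,d}\Big[\max_{x,y}E_x\big[(\mu(y)/\mu(x))^p\big]\le C\Big]=1,\label{eq:main1}\\
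\lim_{n\to\infty}\PP_{n,d}\Big[\max_{x}E_x\big[\,|I_p-E[\psi^p]|\,\big]\le\epsilon\Big]=1.\label{eq:main2}
\end{gather}
\item For $\beta\le\beta_c$ and every $\epsilon>0$ there is $R<\infty$ such that
\begin{equation}\label{eq:main3}
\lim_{n\to\infty}\PP_{n,d}\Big[\min_xE_x\big[\mu(\{y:\dist(x,y)\le R\})\big]\ge1-\epsilon\Big]=1.
\end{equation}
\end{itemize}
\end{theorem}

The variable $\psi$ is the limit of the martingale of \cite{SZ19} on the $d$-regular tree, which corresponds to wired boundary conditions. We recall it in Section~\ref{sec:tree}.

Theorem~\ref{thm:main} should be compared with \cite[Theorems 1.3 and 1.4]{PW23}. On a finite regular tree with $n$ vertices and root $\rt$, there is an interval $(\beta_c,\beta_c^{\mathrm{erg}})$ on which $\mu(\rt)=n^{-\nu+o(1)}$ with $0<\nu<1$, and on which the growth exponent of $E_\rt[\mu(\rt)^{-p}]$ is not linear in $p$. By \eqref{eq:main1}, on the random regular graph $E_x[\mu(x)^{-p}]$ is of order $n^p$ for all $p$ and all $\beta>\beta_c$. Statement \eqref{eq:main1} is long-range order in the form proved on lattices for large $\beta$ in \cite{DSZ10}, here in the whole supercritical phase. To our knowledge, random regular graphs were previously accessible only for small or large $\beta$, through the general methods quoted above. The closest result valid for all $\beta>\beta_c$ is the finiteness of the moments of $\psi$ on the infinite tree, due to Rapenne \cite{Rap22}. We make no claim about the Anderson model itself.

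\medskip
The main difficulty is that $\mu$ is not a local object. In the transient phase the VRJP on the infinite tree has many different mixing fields \cite{Ger19}, so local convergence of the graph does not determine the answer. We use the spatial Markov property on which the analysis of the vacant set of random walk in \cite{CF11} and \cite{Was13} rests: the part of a random graph that a walk has not explored is again a random graph. In those papers the property reduces the vacant set to a model that is already understood. For us it reduces the model to itself.

The proof for $\beta>\beta_c$ has three steps. In the first we stop the walk before it leaves a ball of fixed radius. It then continues as a new VRJP whose weights are larger on the explored part and unchanged elsewhere. By the spatial Markov property, the ball hangs from uniformly chosen edges of a new random regular graph. If random regular graphs had no long-range order, the ball would therefore behave like a finite tree with free boundary. We show in Proposition~\ref{prop:weak} that this contradicts an entropy inequality.

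The second step turns this weak form of order into moment bounds. The spatial Markov property, now applied to two balls, shows that the effective weight between them is proportional to the size of their boundaries. This gives all moments for typical pairs of vertices (Proposition~\ref{prop:half}). A maximum principle extends the bounds to all pairs (Proposition~\ref{prop:all}).

In the third step we identify the limit in \eqref{eq:main2}, by using a local approximation of $\psi$ as a test function for the random Schr\"odinger operator of \cite{STZ17} (Proposition~\ref{prop:profile}). The case $\beta\le\beta_c$ needs no randomness of the graph, and follows from a comparison with branching random walk along self-avoiding paths.

\begin{remark}
Here is the heuristic behind the first step. Let $D(x,y)$ be the relative entropy of the law of $\mu$ under $P_x$ with respect to its law under $P_y$. Suppose that there is no long-range order. A transient walk leaves $x$ for good after a bounded local time, and crossing a long stretch of weakly reinforced edges then takes it to a vertex $z$ for which $D(z,y)$ is on average larger than $D(x,y)$. On a finite tree nothing is wrong with this, since $D(\cdot,y)$ may increase towards the leaves. On a regular graph, however, $z$ is uniformly distributed if $x$ is, so there can be no increase on average.
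\end{remark}

Section~\ref{sec:not} collects notation and known facts. Section~\ref{sec:loc} relates moments of $\mu$ to the local time at the starting point. The spatial Markov property and its two applications are in Section~\ref{sec:markov}. Section~\ref{sec:shape} contains the estimates that hold for a fixed graph, and Theorem~\ref{thm:main} is deduced in Section~\ref{sec:proof}.

\section{Notations and preliminaries}\label{sec:not}

The letters $c$ and $C$ stand for positive finite constants that may change between occurrences. Unless stated otherwise, they depend only on $d$, $\beta$ and the order of the moment under consideration. An event holds asymptotically almost surely (a.a.s.) if its probability tends to one as $n\to\infty$.

\subsection{Random regular graphs}
We write $B(x,r)$ and $S(x,r)$ for the ball and the sphere of radius $r$ around $x$, and $e(A)$ for the number of edges leaving a set $A$. We say that a ball is a tree if the subgraph it induces is one.

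Let $\PP_n$, with expectation $\EE_n$, be the law of the configuration model: each vertex of $V=\{1,\dots,n\}$ carries $d$ half-edges, and these are paired uniformly at random. The resulting multigraph $G$ is simple with probability bounded away from zero, and has law $\PP_{n,d}$ given that it is simple. It is therefore enough to prove \eqref{eq:main1} and \eqref{eq:main2} under $\PP_n$.

Let $\ex_j(x)$ be the number of edges whose nearer endpoint is at distance $j$ from $x$, minus $|S(x,j+1)|$. This counts the edges that close a cycle while a breadth-first search from $x$ processes $S(x,j)$. Put $\rho=\lfloor\frac15\log_{d-1}n\rfloor$. For suitable constants the following hold $\PP_n$-a.a.s.:
\begin{gather}
e(A)\ge c|A|\quad\text{whenever }|A|\le n/2,\label{eq:G1}\\
\sum_{j\le\rho}\ex_j(x)\le1\ \text{ for all $x$, and the sum is $0$ for all but at most $\sqrt n$ vertices $x$},\label{eq:G2}\\
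\sum_{\rho<j\le r}\frac{\ex_j(x)}{(d-1)^j}\le \frac{C(d-1)^r}{n}+n^{-1/10}\quad\text{for all $x$ and all $r\le\log_{d-1}n$}.\label{eq:G3}
\end{gather}
For \eqref{eq:G1} see \cite[Lemma 5.3]{BKW14}. The other two are standard exploration estimates, similar to those in \cite{LS10}. While $S(x,j)$ is processed, at most $d(d-1)^j$ pairs are formed, and each closes a cycle with conditional probability at most $C(d-1)^j/n$. Hence the sum in \eqref{eq:G2} is positive with probability $O(n^{-3/5})$ and exceeds one with probability $O(n^{-6/5})$, which gives \eqref{eq:G2}. Let $Y$ be the sum in \eqref{eq:G3}. Since $n^{1/5}(d-1)^{-j}\le1$ for $j>\rho$, we have $\EE_n[\exp(n^{1/5}Y)]\le\exp(Cn^{1/5}(d-1)^r/n)$. Markov's inequality and a union bound give \eqref{eq:G3}.

We call $G$ \emph{typical} if it satisfies \eqref{eq:G1}--\eqref{eq:G3}. A typical graph is connected and has diameter at most $C\log n$. Moreover, for fixed $R$ and large $n$,
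\begin{equation}\label{eq:G4}
\text{every vertex is within distance $R+1$ of some $x$ for which $B(x,R)$ is a tree.}
\end{equation}
Indeed, the ball of radius $\rho$ around the vertex has at most one cycle, and one can take $R+1$ steps away from it.

\subsection{Reinforced walks}
A network is a finite set $V$ with symmetric weights $W_{xy}\ge0$, $W_{xx}=0$. The VRJP on it jumps from $x$ to $y$ at rate $W_{xy}L_y(t)$. A multigraph is viewed as a network by giving weight $\beta$ to each edge, adding the weights of parallel edges and ignoring loops. We indicate the network by a superscript when necessary. We write $\tau_A$ for the entrance time of $A$, with $L_x(\tau_A)=\infty$ if $A$ is never entered, and
\[
f(y)=\mu(y)/\mu(X_0).
\]

Let $\xi_w$ be an inverse Gaussian variable with mean one and parameter $w>0$, that is, with density $\sqrt{w/(2\pi a^3)}\,e^{-w(a-1)^2/(2a)}$ on $(0,\infty)$. It has moments of all real orders, and
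\begin{equation}\label{eq:IG}
E[\xi_w^p]=E[\xi_w^{1-p}],\qquad E[e^{-tw\xi_w/2}]=e^{-w(\sqrt{1+t}-1)},\qquad E[\xi_w^{1/2}]=m(w).
\end{equation}
The substitution $z=2\sqrt w\sinh(t/2)$ gives $m(w)=E[(1+Z^2/(4w))^{-1/2}]$ with $Z$ standard normal. So $m$ increases continuously and strictly from $0$ to $1$.

We use the following results of \cite{ST15}, \cite{STZ17} and \cite[Lemma 5]{SZ19}. Every network carries a random potential $b=(b_x)_{x\in V}$ for which $H=\operatorname{diag}(b)-W$ is positive definite. For $U\subset V$ let $H_U$ be the restriction of $H$ to $U$, and let $\eta_x=\sum_{y\notin U}W_{xy}$ for $x\in U$. Then $b_U$ has density proportional to
\begin{equation}\label{eq:marg}
\mathbf 1_{\{H_U>0\}}(\det H_U)^{-1/2}\exp\big(-\tfrac12\langle1,H_U1\rangle-\tfrac12\langle\eta,H_U^{-1}\eta\rangle\big).
\end{equation}
In particular its law depends only on $\eta$ and the weights inside $U$, and the potentials on non-adjacent disjoint sets are independent. Given $b_U$, the Schur complement of $H$ on $S=V\setminus U$ is distributed as the operator $H$ of the network on $S$ with weights
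\begin{equation}\label{eq:schur}
w_S(x,y)=W_{xy}+(W_{SU}H_U^{-1}W_{US})(x,y)=\sum_\gamma\frac{W_{\gamma_0\gamma_1}\cdots W_{\gamma_{k-1}\gamma_k}}{b_{\gamma_1}\cdots b_{\gamma_{k-1}}},\qquad x\ne y .
\end{equation}
Here the sum is over all paths $\gamma=(\gamma_0,\dots,\gamma_k)$ from $x$ to $y$ whose interior vertices lie in $U$. We write $E$ for expectation over the potential.

Now let the network be connected. Under $P_x$, the walk and the potential can be realized together so that
\begin{equation}\label{eq:f}
f(y)=H^{-1}(x,y)/H^{-1}(x,x),
\end{equation}
and so that, given $b$, the walk run with the clock $\sum_y(L_y^2-1)$ is the Markov chain that jumps from $y$ to $z$ at rate $\frac12W_{yz}f(z)/f(y)$. The field $u=\log f$ has the following density on $\{u_x=0\}$, where $\mathsf T$ runs over spanning trees:
\begin{equation}\label{eq:dens}
(2\pi)^{-\frac{|V|-1}2}\,e^{-\sum_yu_y}\,e^{-\sum_{\{y,z\}}W_{yz}(\cosh(u_y-u_z)-1)}\Big(\sum_{\mathsf T}\prod_{\{y,z\}\in\mathsf T}W_{yz}e^{u_y+u_z}\Big)^{1/2}.
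\end{equation}
Two consequences can be read off from \eqref{eq:dens}. On a tree, the ratios of $f$ along the edges $e$ oriented away from $x$ are independent, with the laws of $\xi_{W_e}$. On any connected network, for $F\ge0$,
\begin{equation}\label{eq:tilt}
E_y[F(\mu)]=E_x[f(y)F(\mu)].
\end{equation}
By \eqref{eq:schur} with $S=\{x,y\}$, the variable $f(y)$ has under $P_x$, given $b_{V\setminus S}$, the law of $\xi_w$ with $w=w_S(x,y)$. Hence
\begin{equation}\label{eq:sym}
E_x[f(y)]=1,\qquad E_x[f(y)^p]=E_x[f(y)^{1-p}].
\end{equation}

We also need Poudevigne's monotonicity theorem \cite[Theorem 6]{Pou24}: if $W$ is connected, $W\le W'$ and $\phi$ is convex, then
\begin{equation}\label{eq:mono}
E_x^{W'}[\phi(f(y))]\le E_x^{W}[\phi(f(y))].
\end{equation}
Comparison with a spanning tree shows that $f(y)$ has moments of all real orders.

Finally, the VRJP can be restarted at a finite stopping time $\tau$. Put
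\[
W(\tau)_{xy}=W_{xy}L_x(\tau)L_y(\tau)\ge W_{xy}.
\]
It is immediate from the jump rates that, given the past, the processes $L_x(\tau+\cdot)/L_x(\tau)$ are up to a time change the local times of a VRJP with weights $W(\tau)$ started at $X_\tau$. If $\mu'$ is the occupation measure of this new walk, then
\begin{equation}\label{eq:restart}
\frac{\mu(x)}{\mu(y)}=\frac{L_x(\tau)}{L_y(\tau)}\,\frac{\mu'(x)}{\mu'(y)} .
\end{equation}

\subsection{The regular tree}\label{sec:tree}
Let $\TT$ be the $d$-regular tree and $\TT^+$ the tree in which every vertex has $d-1$ children, both with root $\rt$. By \cite{BS12}, the VRJP on $\TT^+$ is transient if and only if $\beta>\beta_c$. In that case $L_\rt(\infty)<\infty$ almost surely, so that
\[
c_0:=E_\rt^{\TT^+}\big[e^{-2\beta(L_\rt(\infty)-1)}\big]>0 .
\]
Suppose that a walk on a tree enters a copy of $\TT^+$ for the first time, from a parent with local time at most $2$. Until it returns to the parent, it is a VRJP on $\TT^+$ killed at rate at most $2\beta$ while at the root. Hence
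\begin{equation}\label{eq:escape}
\text{with conditional probability at least $c_0$ it never returns to the parent.}
\end{equation}

By \cite[Proposition 1, Theorems 1 and 2]{SZ19}, there is a potential $b$ on $\TT$ with the finite marginals \eqref{eq:marg}, and
\begin{equation}\label{eq:psi}
\psi_r(x)=(H_U^{-1}\eta)(x),\qquad U=B(x,r),
\end{equation}
is a martingale in $r$ with mean one. Its almost sure limit $\psi(x)$ satisfies $H\psi=0$. The variable in Theorem~\ref{thm:main} is $\psi=\psi(\rt)$.

\section{Local time at the starting point}\label{sec:loc}

\subsection{Effective weights}
For disjoint non-empty sets $A,A'$ in a network and $s>0$, define
\[
w(A,A')=\sum_{x\in A,\,y\in A'}w_{A\cup A'}(x,y),\qquad q_s(A,A')=E\big[1-e^{-sw(A,A')}\big].
\]
We also set $w(x,x)=\infty$ and $q_s(x,x)=1$. By \eqref{eq:marg}, the law of $w(A,A')$ does not change when $A$ or $A'$ is contracted to a single vertex. Effective weights of this kind are used in \cite{Pou24} and \cite{PW23}. We prove the properties we need.

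\begin{lemma}\label{lem:q}
\leavevmode
\begin{enumerate}
\item For $x\notin A'$ we have $q_s(x,A')=P_x[L_x(\tau_{A'})\le1+s]$.
\item $q_s(A,A')$ is symmetric, and non-decreasing in $A$, $A'$ and the weights.
\item For every integer $j\ge1$ we have $1-q_{(1+s)^j-1}(A,A')\le(1-q_s(A,A'))^j$.
\item In a multigraph, $E[w(A,A')^2]\le C\,e(A)^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), contract $A'$ to a vertex $y$ and write $w=w(x,y)$. Both sides vanish if $x$ and $y$ are not connected, so we may assume that the network is connected. By \eqref{eq:f} we have $(Hf)(v)=0$ for $v\neq x$, so the Markov chain described there leaves $v$ at rate $b_v/2$. Along a path the ratios of $f$ telescope. Hence, while at $x$, the chain starts excursions that reach $y$ at rate $wf(y)/2$, and $L_x(\tau_y)^2-1$ is exponential with this rate. Given $w$, the variable $f(y)$ has the law of $\xi_w$. Now \eqref{eq:IG} with $1+t=(1+s)^2$ gives $P_x[L_x(\tau_y)>1+s]=E[e^{-sw}]$.

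In (2), symmetry is clear, and monotonicity in the sets follows from (1) after contracting one of them. For the weights, contract the sets to $x$ and $y$. The event in (1) is decided at an almost surely finite time, so its probability is continuous in $W$, and we may assume that all weights are positive. The function $J(a)=(a-1)^2/(2a)$ increases on $[1,\infty)$. Choose $a_0>1$ with $J(a_0)=s$, and let $\phi(a)=(a-a_0)_+$. For $t\ge1$,
\[
g_t(w):=\frac{E[\phi(\xi_{w+t})]}{E[\phi(\xi_t)]}=\sqrt{1+w/t}\int e^{-wJ(a)}\,\nu_t(da),
\]
where $\nu_t$ is the probability measure with density proportional to $\phi(a)a^{-3/2}e^{-tJ(a)}$. We have $g_t(w)\le\sqrt{1+w}\,e^{-sw}$. As $t\to\infty$, the measure $\nu_t$ concentrates at $a_0$, so $g_t(w)\to e^{-sw}$. Adding $t$ to $W_{xy}$ adds $t$ to $w(x,y)$. Thus \eqref{eq:mono}, applied after this addition, says that $E[g_t(w(x,y))]$ is non-increasing in $W$. Let $t\to\infty$.

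For (3), contract $A$ to $x$ and restart the walk when $L_x$ reaches $(1+s)^i$. Suppose that $A'$ has not been entered by then. The new weights are larger, so by (1) and (2) the conditional probability that $L_x$ reaches $(1+s)^{i+1}$ before $\tau_{A'}$ is at most $1-q_s(x,A')$.

For (4), contract $A\cup A'$ to one vertex, and let $f$ be the field \eqref{eq:f} of the walk started there. For $v\notin A\cup A'$ in its component, $f(v)$ is the sum over all paths from $v$ stopped on entering $A\cup A'$, weighted as in \eqref{eq:schur} with an additional factor $1/b_v$. Decomposing by the first step gives $w(A,A')\le\beta\sum f(v)$, where the sum is over the edges $(x,v)$ leaving $A$ and $f=1$ on $A'$. Comparison with a spanning tree containing such an edge gives $E[f(v)^2]\le E[\xi_\beta^2]$.
\end{proof}

The next lemma gives high moments of the local time when $q_s$ is bounded below for a small value of $s$.

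\begin{lemma}\label{lem:mom}
Consider a multigraph with degrees at most $d$ and disjoint sets $A\ni x$ and $A'\supset T$. Suppose that $A$ is connected, that every vertex of $A'$ is joined to $T$ within $A'$, and that $|A|+|A'\setminus T|\le N$. Let $p>0$ and $\theta\in(0,1)$. If
\[
q_s(A,A')\ge\theta\qquad\text{and}\qquad(1+s)^{2p}(1-\theta)<1,
\]
then $E_x[L_x(\tau_T)^p]$ is bounded by a constant depending only on $s,\theta,p,N,d$ and $\beta$.
\end{lemma}

\begin{proof}
Write $w=w(A,A')$. By Lemma~\ref{lem:q}(3) and Markov's inequality, $w\le(1+s)^{-j}$ has probability at most $e(1-\theta)^j$. This bounds $E[w^{-2p}]$.

Extend each path counted by $w$ by a fixed shortest path in $A$ from $x$ to its first vertex, and by a fixed shortest path in $A'$ from its last vertex to $T$. This maps the paths injectively to paths counted by $w(x,T)$. Therefore
\[
w(x,T)\ge w\prod_{v\in(A\cup A')\setminus T}\min(1,\beta/b_v).
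\]
By \eqref{eq:marg} with $U=\{v\}$, all positive moments of $b_v$ are bounded. H\"older's inequality thus bounds $E[w(x,T)^{-p}]$. By Lemma~\ref{lem:q}(1), $L_x(\tau_T)-1$ is distributed as an independent standard exponential variable divided by $w(x,T)$, and the claim follows.
\end{proof}

For a connected network and $p>1$, let
\[
M_p(x,y)=E_y[f(x)^p]^{1/p},\qquad M_p^*=\max_{x,y}M_p(x,y).
\]
These numbers are finite and at least one. We set them to $\infty$ on a disconnected network. They obey a maximum principle.

\begin{lemma}\label{lem:max}
On a connected network, if $y\in T$ and $x\notin T$, then
\[
M_p(x,y)\le E_x\big[L_x(\tau_T)^{p-1}\big]\,\max_{z\in T}M_p(z,y).
\]
\end{lemma}

\begin{proof}
Put $\tau=\tau_T$ and $z=X_\tau$, and note that $L_y(\tau)=1$. We use \eqref{eq:tilt}, then \eqref{eq:restart}, and then \eqref{eq:tilt} for the new weights:
\[
M_p(x,y)^p=E_x\big[(\mu(x)/\mu(y))^{p-1}\big]=E_x\Big[L_x(\tau)^{p-1}\,E_y^{W(\tau)}\big[f(z)f(x)^{p-1}\big]\Big].
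\]
By H\"older's inequality and \eqref{eq:mono}, the inner expectation is at most $M_p(z,y)M_p(x,y)^{p-1}$. Divide by $M_p(x,y)^{p-1}$.
\end{proof}

In a multigraph, the walk at $x$ jumps to a given neighbour $z$ at rate at least $\beta$. Lemma~\ref{lem:max} with $T=\{y,z\}$ therefore gives
\begin{equation}\label{eq:nb}
M_p(x,y)\le C\,M_p(z,y)\qquad\text{for neighbours $x$ and $z$}.
\end{equation}

\subsection{Estimates on the tree}
The moment bound for $\psi_r$ in part (1) below is essentially the result of \cite{Rap22}, and part (2) is analogous to an estimate in \cite{Aid08}. Let $\sigma_j$ be the first time at which the walk is at level $j$, that is, at distance $j$ from the root.

\begin{lemma}\label{lem:tree}
Let $\beta>\beta_c$.
\begin{enumerate}
\item On $\TT$, we have $\sup_rE_\rt[L_\rt(\sigma_r)^p]<\infty$ and $\sup_rE[\psi_r(\rt)^p]<\infty$ for all $p\in\RR$.
\item On $\TT^+$, a given vertex of level $j$ is visited with probability at most $C(d-1)^{-j}$.
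\item On $\TT$, fix $\ell\ge1$. Let $J$ be the first $j\ge\ell$ such that the last $\ell+1$ vertices $v$ of the geodesic from $\rt$ to $X_{\sigma_j}$ all satisfy $L_v(\sigma_j)\le2$. Then $J<\infty$ almost surely.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $p>1$, $A=B(\rt,R)$ and $k=e(A)$. Contract $A$ and start the walk there. It jumps before time $1/k$ with probability $1-e^{-\beta}$. By \eqref{eq:escape} and Lemma~\ref{lem:q}(1), in the ball of radius $r>R$ we get
\[
q_{1/k}(A,S(\rt,r))\ge(1-e^{-\beta})c_0 .
\]
The right-hand side does not depend on $R$. For $R$ large, Lemma~\ref{lem:mom} thus gives the first bound. Next, $\psi_r(\rt)$ has the law of $f(\rt)$ under $P_y$, where $y$ is the contracted sphere $S(\rt,r+1)$. So Lemma~\ref{lem:max} with $T=\{y\}$ gives the second bound. The other values of $p$ follow from $L_\rt\ge1$ and \eqref{eq:sym}.

(2) By symmetry it suffices to bound the expected number of visited vertices of level $j\ge1$. For $v$ of level $j-1$, let $t_v$ be the time spent at $v$ before the first jump from $v$ to a child, or the total time spent at $v$ if there is no such jump. Let $N$ be the number of these first jumps that occur with $t_v\le1$. By \eqref{eq:escape}, each of them is the last with conditional probability at least $c_0$, so $E_\rt[N]\le1/c_0$. First jumps occur at rate $(d-1)\beta$, hence
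\[
E_\rt[N]=(d-1)\beta\,E_\rt\Big[\sum_v\min(t_v,1)\Big]\ge(d-1)\beta\,E_\rt\big[\#\{v:t_v>1\}\big].
\]
The number of visited vertices of level $j$ is at most $(d-1)(N+\#\{v:t_v>1\})$, which proves the claim.

(3) Let $i\ge1$. Given the past at time $\sigma_i$, the total time spent at level $i$ before $\sigma_{i+1}$ is exponential with rate $(d-1)\beta$. So with probability at least $c$, at time $\sigma_{i+1}$ the walk is at a new vertex whose parent has local time at most $2$. From such a position, with probability at least $c$, the next jump occurs within unit time and leads to a child, which is again such a position. Thus $j=i+\ell+1$ has the required property with conditional probability at least $c^{\ell+1}$. Apply this to the multiples $i$ of $\ell+1$.
\end{proof}

By part (1), for $\beta>\beta_c$ the variable $\psi$ is positive with mean one, and $\psi_r(\rt)^p\to\psi^p$ in $L^1$ for every real $p$. Also,
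\begin{equation}\label{eq:C0}
C_0:=\sup_rE^{\TT}_\rt[\log L_\rt(\sigma_r)]<\infty .
\end{equation}

\section{The unexplored part of the graph}\label{sec:markov}

Throughout this section $\beta>\beta_c$. We first state the spatial Markov property, which is the counterpart of \cite[Lemma 4.2]{Was13}. We close up the unexplored part of the graph so that it is exactly regular.

Let $U\subset V$, and let $\pi$ be a pairing of all but $2m$ of the half-edges of $U$. List the remaining half-edges of $U$ as $h_1,\dots,h_{2m}$. Let $\cE(U,\pi)$ be the event that the pairs with both half-edges in $U$ are exactly those of $\pi$. On this event $h_i$ has a partner $h_i'$ outside $U$. Let $G^\circ$ be obtained by deleting $U$ and pairing $h'_{2i-1}$ with $h'_{2i}$ for each $i$. We call the oriented edge $(h'_{2i-1},h'_{2i})$ the $i$-th \emph{marked edge}.

\begin{lemma}\label{lem:markov}
Given $\cE(U,\pi)$, the graph $G^\circ$ is a configuration model on $V\setminus U$. Given also $G^\circ$, the marked edges are a uniformly chosen sequence of $m$ distinct edges, with independent uniform orientations.
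\end{lemma}

\begin{proof}
The construction is a bijection from the pairings in $\cE(U,\pi)$ to the pairings of the half-edges of $V\setminus U$ equipped with a sequence of $m$ distinct edges, each oriented. The number of such sequences is the same for every pairing.
\end{proof}

\subsection{A weak form of long-range order}
For a multigraph on $n$ vertices let
\[
\Lambda(G)=\max_y\frac1n\sum_xq_1(x,y).
\]

\begin{proposition}\label{prop:weak}
For every $\epsilon>0$ there is $\lambda>0$ such that $\limsup_n\PP_n[\Lambda(G)<\lambda]\le\epsilon$.
\end{proposition}

We prove this by estimating a relative entropy in two ways. On a connected network let
\[
D(x,y)=-E_x[\log f(y)]=E_x[f(y)-1-\log f(y)]\ge0 .
\]
By \eqref{eq:mono}, $D$ is non-increasing in the weights. On a tree it is the sum of the positive numbers $-E[\log\xi_{W_e}]$ over the edges $e$ between $x$ and $y$. In a multigraph, comparison with a spanning tree containing a geodesic gives $D(x,y)\le C\dist(x,y)$.

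Let $\delta=-E[\log\xi_{4\beta}]$, and fix $\ell$ such that
\begin{equation}\label{eq:ell}
\ell\delta/4>C_0 .
\end{equation}
With $J$ as in Lemma~\ref{lem:tree}(3), fix $r\ge2$ such that $P^\TT_\rt[J\le r]\ge1/2$, and let $\tau=\sigma_{\min(J,r)}$. If $B(x,r)\subset G$ is a tree, then $\tau$ also makes sense for the walk on $G$ started at $x$. For connected $G$ and such $x$ put
\[
\Delta(x)=E_x\big[D^{W(\tau)}(X_\tau,x)\big].
\]
In all other cases put $\Delta(x)=0$.

\begin{lemma}\label{lem:upper}
Uniformly over typical graphs, $\frac1n\sum_x\Delta(x)\le C_0+o(1)$.
\end{lemma}

\begin{proof}
Let $V'$ be the set of $x$ for which $B(x,r)$ is a tree, and fix $y\in V$. By \eqref{eq:restart} and $L_y\ge1$,
\[
\log\frac{\mu(x)}{\mu(y)}\le\log L_x(\tau)+\log\frac{\mu'(x)}{\mu'(X_\tau)}-\log\frac{\mu'(y)}{\mu'(X_\tau)} .
\]
Take expectations under $P_x$, for $x\in V'$. Since $D^{W(\tau)}\le D$, we obtain
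\[
D(x,y)\le C_0-\Delta(x)+\sum_z\kappa(\dist(x,z))\,D(z,y),
\]
where $\kappa(j)$ is the probability on $\TT$ that $X_\tau$ is a given vertex of level $j$. Spheres in $G$ are no larger than spheres in $\TT$, so $\sum_x\kappa(\dist(x,z))\le1$ for every $z$. Summing over $x\in V'$ gives
\[
\sum_x\Delta(x)\le C_0n+\sum_{z\notin V'}D(z,y)\le C_0n+C\sqrt n\log n
\]
for large $n$, by \eqref{eq:G2} and the bound on the diameter.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:weak}]
Suppose that the claim fails. Then along a subsequence there are $\lambda_n\to0$ such that the events
\[
\cE_n=\{G\text{ is typical and }\Lambda(G)\le\lambda_n\}
\]
have probability bounded away from zero. We will contradict Lemma~\ref{lem:upper}.

Let $B=B(1,r)$, $U=B(1,r-1)$ and $S=S(1,r)$. The ball $B$ is a.a.s.\ a tree, and then $|S|=k:=d(d-1)^{r-1}$, an even number. On this event let $\omega(a,a')=w_B(a,a')$ for distinct $a,a'\in S$. This is the total weight of the paths from $a$ to $a'$ through $V\setminus B$.

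We first express $\Delta(1)$ in terms of $\omega$. The weights $W(\tau)$ and $W$ agree on all edges that meet $V\setminus B$, so they give $b_{V\setminus B}$ the same law. Conditioning on this potential and using \eqref{eq:schur}, we get for connected $G$
\[
\Delta(1)=E[\Gamma(\omega)],\qquad\text{where }\ \Gamma(\omega)=E_\rt^{\TT}\big[D^{W(\tau)+\omega}(X_\tau,\rt)\big].
\]
In the definition of $\Gamma$ the array $\omega$ is fixed, and $D$ refers to the ball $B(\rt,r)\subset\TT$ with weights $W(\tau)$ and additional weights $\omega$ between its leaves. The function $\Gamma$ is non-negative and does not depend on $n$. It is lower semicontinuous by Fatou's lemma, since \eqref{eq:dens} is continuous in the weights. On $\{J\le r\}$, at least $\ell$ edges between $\rt$ and $X_\tau$ have $W(\tau)\le4\beta$, so $\Gamma(0)\ge\ell\delta/2$. Hence there is $t>0$, independent of $n$, such that
\begin{equation}\label{eq:lower}
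\Delta(1)\ge\frac{\ell\delta}4\,P\big[\max\omega\le t\big]
\end{equation}
whenever $G$ is connected and $B$ is a tree.

We now show that $\omega$ is small on $\cE_n$. Condition on $U$ and on the pairs $\pi$ inside $U$, assuming that they form a tree. This is conditioning on $\cE(U,\pi)$. Take any two of the $k$ remaining half-edges of $U$ and list them as $h_1$ and $h_3$. Let $a$ and $a'$ be the vertices carrying $h_1'$ and $h_3'$. By Lemma~\ref{lem:markov}, given $G^\circ$, the pair $(a,a')$ takes each value with probability at most $2/|V\setminus U|^2$. Thus
\begin{equation}\label{eq:cav1}
\EE_n\big[q_1^{G^\circ}(a,a')\,\big|\,U,\pi,G^\circ\big]\le2\Lambda(G^\circ).
\end{equation}
Suppose that $B$ is a tree. The edges meeting $V\setminus B$ are the same in $G$ and $G^\circ$, and the paths counted by $\omega(a,a')$ are among those counted by $w(a,a')$ in $G^\circ$. Therefore
\begin{equation}\label{eq:cav2}
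E\big[1-e^{-\omega(a,a')}\big]\le q_1^{G^\circ}(a,a').
\end{equation}
Moreover, the walks on $G$ and $G^\circ$ started outside $U$ agree until they enter $S$. Lemma~\ref{lem:q}(1) and a union bound give $q_1^{G^\circ}(x,y)\le\sum_{z\in S\cup\{y\}}q_1^G(x,z)$ for $x,y\notin U$. For large $n$ this implies
\begin{equation}\label{eq:cav3}
\Lambda(G^\circ)\le2(k+1)\Lambda(G).
\end{equation}
Combining \eqref{eq:cav1}--\eqref{eq:cav3}, we find
\[
\EE_n\Big[E\big[1-e^{-\omega(a,a')}\big];\ \cE_n,\ B\text{ is a tree}\Big]\le4(k+1)\lambda_n\longrightarrow0 .
\]

There are fewer than $k^2$ choices of the two half-edges. With \eqref{eq:lower} we conclude that $\EE_n[\Delta(1);\cE_n]\ge\frac{\ell\delta}4\PP_n[\cE_n]-o(1)$. On the other hand, $\cE_n$ is invariant under relabelling of the vertices, so Lemma~\ref{lem:upper} gives $\EE_n[\Delta(1);\cE_n]\le C_0\PP_n[\cE_n]+o(1)$. This contradicts \eqref{eq:ell}.
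\end{proof}

We will need Proposition~\ref{prop:weak} with the maximum over $y$ replaced by an average.

\begin{lemma}\label{lem:avg}
For every $\lambda>0$ there is $\lambda'>0$ such that every multigraph on $n$ vertices with $\Lambda(G)\ge\lambda$ satisfies $n^{-2}\sum_{x,y}q_1(x,y)\ge\lambda'$.
\end{lemma}

\begin{proof}
Let $h(x,y)=E[m(w(x,y))]$, where $m(0)=0$ and $m(\infty)=1$. This vanishes if $x$ and $y$ lie in different components. If they both lie in the component of a vertex $o$, then \eqref{eq:IG} and \eqref{eq:tilt} give
\[
h(x,y)=E_x[f(y)^{1/2}]=E_o[f(x)^{1/2}f(y)^{1/2}].
\]
So $h$ is positive semidefinite with unit diagonal. By the Cauchy--Schwarz inequality, $(\frac1n\sum_xh(x,y))^2\le n^{-2}\sum_{x,x'}h(x,x')$ for every $y$. Both $m(w)$ and $1-e^{-w}$ are increasing homeomorphisms from $[0,\infty]$ to $[0,1]$. For any random $w$, a positive lower bound on the mean of one of them therefore gives a positive lower bound on the mean of the other. Apply this on both sides.
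\end{proof}

\subsection{Moments for typical pairs of vertices}
We say that a vertex $y$ is \emph{$(p,K)$-good} if $M_p(x,y)\le K$ for at least $n/2$ vertices $x$.

\begin{proposition}\label{prop:half}
For every $p>1$ and $\epsilon>0$ there is $K$ such that
\[
\liminf_{n\to\infty}\PP_n[\text{there is a $(p,K)$-good vertex}]\ge1-4\epsilon .
\]
\end{proposition}

\begin{proof}
Take $\lambda$ from Proposition~\ref{prop:weak} and $\lambda'$ from Lemma~\ref{lem:avg}. Let $R\ge1$, to be chosen later, and let $k=d(d-1)^R$. A.a.s., the set $U=B(1,R)\cup B(2,R)$ induces two disjoint trees. We condition on $U$ and on the pairs inside it. We list first the $k$ remaining half-edges of $B(1,R)$, then those of $B(2,R)$, and apply Lemma~\ref{lem:markov}. Since $G^\circ$ is again a configuration model, with probability at least $1-\epsilon-o(1)$,
\begin{equation}\label{eq:Gcirc}
\text{the average of $q_1^{G^\circ}$ over all pairs of vertices is at least $\lambda'$.}
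\end{equation}
Note that $\lambda'$ does not depend on $R$.

Let $Y_i$ be the set of endpoints of the $i$-th marked edge, and $a_i$ its initial vertex, for $1\le i\le k$. A.a.s.\ these $2k$ endpoints are distinct, which we assume from now on. Then $A=B(1,R+1)$ and $A'=B(2,R+1)$ are disjoint. Let $Y=\bigcup_iY_i$, and define in $G^\circ$
\[
\kappa_{ij}=\sum_{x\in Y_i,\,y\in Y_j}E[w_Y(x,y)],\qquad\kappa_i=\sum_{j\ne i}\kappa_{ij}=E[w(Y_i,Y\setminus Y_i)].
\]
The potential outside $U\cup Y$ has the same law in $G$ and in $G^\circ$. Comparing the sums over paths, we see that in $G$
\[
E[w(A,A')]=Z:=\sum_{i\le k/2<j}\kappa_{ij}.
\]

We claim that $Z$ is of order $k$. By Lemma~\ref{lem:q}(2) and (4), for all $j\neq i$,
\[
q_1^{G^\circ}(a_i,a_j)\le\kappa_i\le C .
\]
Given $G^\circ$, the vertices $a_1,\dots,a_k$ are within total variation distance $o(1)$ of independent uniform vertices. Under \eqref{eq:Gcirc}, Chebyshev's inequality for the sum of the $k/2$ terms $q_1^{G^\circ}(a_{2i-1},a_{2i})$ shows that $\sum_i\kappa_i\ge\lambda'k/4$, except with probability $C/(\lambda'^2k)+o(1)$.

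Next, given $G^\circ$ and the set of marked edges, their order is uniform. Two given marked edges fall in different halves with probability at least $1/2$, so the conditional mean of $Z$ is at least $\frac14\sum_i\kappa_i$. A transposition changes $Z$ by at most $2\max_i\kappa_i\le C$. Revealing the order one position at a time thus gives a martingale with bounded increments, and the conditional variance of $Z$ is at most $Ck$. Altogether,
\begin{equation}\label{eq:Z}
\PP_n[Z\ge\lambda'k/32]\ge1-\epsilon-\frac{C}{\lambda'^2k}-o(1).
\end{equation}

By Lemma~\ref{lem:q}(4) we have $E[w(A,A')^2]\le Ck^2$. On the event in \eqref{eq:Z}, the Paley--Zygmund inequality therefore gives $q_{1/k}(A,A')\ge\theta$, where $\theta\in(0,1)$ depends on $\lambda'$ but not on $R$. Now choose $R$ so large that $C/(\lambda'^2k)\le\epsilon$ and $(1+1/k)^{2p}(1-\theta)<1$. Lemmas~\ref{lem:mom} and~\ref{lem:max}, with $x=1$ and $T=\{2\}$, give a constant $K\ge1$ with
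\[
\PP_n[M_p(1,2)\le K]\ge1-2\epsilon-o(1).
\]
By symmetry and Markov's inequality, with probability at least $1-4\epsilon-o(1)$, at least half of all pairs $(x,y)$ satisfy $M_p(x,y)\le K$. In that case some $y$ is $(p,K)$-good.
\end{proof}

\section{Shape of the occupation measure}\label{sec:shape}

In this section the graph is deterministic.

\subsection{Moments for all pairs of vertices}

\begin{proposition}\label{prop:all}
Let $\beta>\beta_c$, $p>1$ and $K\ge1$. There is $K'$ such that for large $n$, every typical graph with a $(2p,K)$-good vertex satisfies $M_p^*\le K'$.
\end{proposition}

\begin{proof}
Let $y$ be $(2p,K)$-good, and write $M(x)=M_{2p}(x,y)$. By \eqref{eq:tilt}, the Cauchy--Schwarz inequality and \eqref{eq:sym},
\[
E_x[f(z)^p]=E_y[f(x)^{1-p}f(z)^p]\le E_y[f(x)^{2p-1}]^{1/2}\,E_y[f(z)^{2p}]^{1/2}.
\]
So $M_p^*\le\max_xM(x)^2$, and it suffices to bound $M$.

Let $\alpha>0$ be small and $R$ large, to be chosen below, and let $r$ be the largest integer with $(d-1)^r\le\alpha n$. By \eqref{eq:G1}, the set $\{M\le K\}$ has a neighbourhood $T$, of radius depending only on $\alpha$ and $d$, such that $|V\setminus T|\le\alpha^2n$. We have $y\in T$, and $M$ is bounded on $T$ by \eqref{eq:nb}. By \eqref{eq:nb} and \eqref{eq:G4}, it is enough to bound $M(x)$ when $B(x,R+1)$ is a tree and $A=B(x,R)$ does not meet $T$. Let $k=e(A)=d(d-1)^R$. We will show that for small $\alpha$ and all large $R$, if $n$ is large enough,
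\begin{equation}\label{eq:goal}
q_{1/k}(A,T)\ge(1-e^{-\beta})c_0/2 .
\end{equation}
For $R$ large, Lemma~\ref{lem:mom} with $A'=T$ and Lemma~\ref{lem:max} then complete the proof.

Call $v\in S(x,j)$, $j\ge1$, \emph{regular} if it has one edge to $S(x,j-1)$ and $d-1$ edges to $S(x,j+1)$. At most $\ex_{j-1}(x)+2\ex_j(x)$ vertices of $S(x,j)$ are irregular. Fix a covering map $\TT\to G$ that sends $\rt$ to $x$. Call a vertex of $\TT$ \emph{accessible} if all its strict ancestors other than $\rt$ have regular images. By induction on $j$, accessible vertices of level $j$ are mapped into $S(x,j)$, a regular vertex has at most one accessible preimage, and any vertex has at most $d$.

Contract $A$ in $G$ and $B(\rt,R)$ in $\TT$, and start a VRJP at the contracted vertex of each. As long as the walk on $\TT$ has visited no vertex with irregular image, its position and all neighbours of its position have the same local times as their images. So until such a vertex is visited, we may take the walk on $G$ to be the image of the walk on $\TT$.

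The first jump occurs before time $1/k$ with probability $1-e^{-\beta}$. We condition on this event. By \eqref{eq:escape}, with probability at least $c_0$ the first excursion on $\TT$ never ends, and so reaches level $r$. In that case the first excursion on $G$ enters $T$, unless the excursion on $\TT$ visits one of the following:
\begin{itemize}
\item an accessible vertex of some level $j\in(R,r]$ with irregular image;
\item an accessible vertex of level $r$ with image outside $T$.
\end{itemize}
The excursion is a killed VRJP on one of $k$ copies of $\TT^+$, chosen uniformly. By Lemma~\ref{lem:tree}(2), it visits a given vertex of level $j$ with probability at most $C(d-1)^{-j}$. Since $\ex_j(x)=0$ for $j\le R$, properties \eqref{eq:G2} and \eqref{eq:G3} bound the probability of the two exceptions by
\[
C\sum_{R<j\le r}\frac{\ex_j(x)}{(d-1)^j}+\frac{C\alpha^2n}{(d-1)^r}\le C\big((d-1)^{-R}+\alpha+n^{-1/10}\big).
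\]
This is less than $c_0/2$ for small $\alpha$ and large $R$ and $n$. Now \eqref{eq:goal} follows from Lemma~\ref{lem:q}(1).
\end{proof}

\subsection{Limit of the participation ratios}

\begin{proposition}\label{prop:profile}
Let $\beta>\beta_c$. Consider a sequence of typical graphs with $n\to\infty$, along which $M_p^*$ is bounded for each $p>1$. Then for every $p\in\RR$,
\[
\max_oE_o\big[(I_p-E[\psi^p])^2\big]\longrightarrow0 .
\]
\end{proposition}

\begin{proof}
We work under $P_o$, and all estimates are uniform in $o$. Fix $r$. Define $g(x)$ on $G$ by the formula \eqref{eq:psi} if $B(x,r)$ is a tree, and set $g(x)=1$ otherwise. By \eqref{eq:marg} and Lemma~\ref{lem:tree}(1), every moment of $g(x)$ of real order is bounded uniformly in $x$, $r$ and $n$. The same is true of $f(x)$, by assumption and \eqref{eq:sym}.

If $B(x,r+1)$ is a tree, then $E[g(x)(Hg)(x)]$ equals its value on $\TT$,
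\[
\epsilon_r=E\Big[\psi_r(\rt)\Big(b_\rt\psi_r(\rt)-\beta\sum_{y\in S(\rt,1)}\psi_r(y)\Big)\Big].
\]
Since $H\psi=0$, the moment bounds imply $\epsilon_r\to0$. By \eqref{eq:G2}, for large $n$,
\begin{equation}\label{eq:energy}
E[\langle g,Hg\rangle]\le|\epsilon_r|n+C\sqrt n .
\end{equation}

Let $\chi=\log(f/g)$. Expanding both sides verifies the usual ground state representation
\[
\langle g,Hg\rangle=\sum_x\frac{g(x)^2}{f(x)}(Hf)(x)+\sum_{\{x,y\}}W_{xy}\,g(x)g(y)\big(2\cosh(\chi(x)-\chi(y))-2\big).
\]
The first sum is non-negative by \eqref{eq:f}, and $2\cosh t-2\ge t^2$. Let $\log\Phi$ be a median of the $n$ values of $\chi$. We apply \eqref{eq:G1} to the level sets of $\chi$, and then use the Cauchy--Schwarz inequality, the negative moments of $g$ and \eqref{eq:energy}. This gives
\[
\frac1n\sum_xE_o\big[|\chi(x)-\log\Phi|\big]\le\frac Cn\sum_{\{x,y\}}W_{xy}E_o\big[|\chi(x)-\chi(y)|\big]\le C\big(|\epsilon_r|+n^{-1/2}\big)^{1/2}.
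\]
Thus, for a uniformly chosen vertex $x$, the ratio $f(x)/(\Phi g(x))$ tends to one in probability as $n\to\infty$ and then $r\to\infty$.

By the definition of a median, $\Phi^p\le\frac2n\sum_x(f(x)/g(x))^p$ for every real $p$, so all moments of $\Phi$ are bounded too. By uniform integrability, in the same double limit,
\[
\frac1n\sum_x\big|\Phi^{-p}f(x)^p-g(x)^p\big|\longrightarrow0\qquad\text{in }L^1.
\]
The variables $g(x)$ and $g(y)$ are independent when $\dist(x,y)>2r+1$. Hence $\frac1n\sum_xg(x)^p$ converges in $L^2$ to $E[\psi_r(\rt)^p]$, which tends to $E[\psi^p]$ as $r\to\infty$. We use this with the exponents $p$ and $1$ in
\[
I_p=\frac{\frac1n\sum_xf(x)^p}{\big(\frac1n\sum_xf(x)\big)^p}.
\]
The factor $\Phi$ cancels and $E[\psi]=1$. Since $I_p$ does not depend on $r$, it converges to $E[\psi^p]$ in probability as $n\to\infty$. By the inequalities of Jensen and H\"older, all moments of $I_p$ are bounded, so the convergence holds in $L^2$.
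\end{proof}

\subsection{Localization}
The following argument combines the expansion in self-avoiding paths familiar from \cite{AM93} with the standard first moment estimates for a branching random walk below a barrier. For the tree itself, including the critical point, see \cite{Rap22} and \cite{PW23}.

\begin{proposition}\label{prop:local}
Let $\beta\le\beta_c$ and $\epsilon>0$. There is $R$ such that $E_x[\mu(V\setminus B(x,R))]\le\epsilon$ for every finite connected simple graph with degrees at most $d$ and every vertex $x$.
\end{proposition}

\begin{proof}
For a self-avoiding path $\gamma=(\gamma_0,\dots,\gamma_k)$ from $x$ with $k\ge1$, let
\[
U_\gamma=V\setminus\{\gamma_0,\dots,\gamma_{k-1}\},\qquad a_\gamma=\beta H_{U_\gamma}^{-1}(\gamma_k,\gamma_k).
\]
Write $\gamma^i=(\gamma_0,\dots,\gamma_i)$. Expand $H^{-1}(x,y)$ in paths, and decompose each path repeatedly at the last visit to its starting point. By \eqref{eq:f} this yields, for $y\neq x$,
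\[
f(y)=\sum_\gamma\prod_{i=1}^{|\gamma|}a_{\gamma^i},
\]
where the sum is over the self-avoiding paths from $x$ to $y$.

Fix $\gamma$ and let $w=w(\gamma_k,V\setminus U_\gamma)\ge\beta$. If we contract $V\setminus U_\gamma$ and start the walk there, then the field at $\gamma_k$ equals $wa_\gamma/\beta$. Hence, given the potential off $\gamma$, the variable $a_\gamma$ has the law of $\beta\xi_w/w$. Its density is proportional to $a^{-3/2}\exp(-\frac\beta{2a}-\frac{w^2a}{2\beta})$, so it is stochastically dominated by $\xi_\beta$. The conditional quantile transform therefore gives a variable $\bar a_\gamma\ge a_\gamma$ which has the law of $\xi_\beta$, is a function of $b_{U_\gamma}$, and is independent of the potential off $\gamma$. The potential off $\gamma^i$ determines $\bar a_{\gamma^j}$ for all $j>i$. So along each path the variables $\bar a_{\gamma^i}$ are independent. Let $\Pi_\gamma$ be their product.

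Let $(Z_k)$ be the random walk from $0$ whose steps have density proportional to $e^{-\beta\cosh t}$. This is the law of $\log\xi_\beta$ tilted by $\xi_\beta^{1/2}/m(\beta)$. There are at most $2(d-1)^k$ self-avoiding paths of length $k$ from $x$, and $(d-1)m(\beta)\le1$. Thus for every $F\ge0$,
\[
E\Big[\sum_{|\gamma|=k}F(\log\Pi_{\gamma^1},\dots,\log\Pi_{\gamma^k})\Big]\le2E\big[e^{-Z_k/2}F(Z_1,\dots,Z_k)\big].
\]
Let $K>0$. Summing over the time of first passage above $K$ shows that $\max_\gamma\Pi_\gamma>e^K$ has probability at most $2e^{-K/2}$. Since $\mu\le f$, it follows that
\begin{equation}\label{eq:tail}
E_x[\mu(V\setminus B(x,R))]\le2e^{-K/2}+2\sum_{k>R}E\Big[e^{Z_k/2};\ \max_{i\le k}Z_i\le K\Big].
\end{equation}
The steps of $Z$ are symmetric with finite variance. From any point of $[K-j,K-j+1]$, $j\ge1$, the walk exceeds $K$ within $j^2$ steps with probability at least $c$. It therefore visits this interval on average at most $Cj^2$ times before exceeding $K$. So the series in \eqref{eq:tail}, taken over all $k$, is at most $C\sum_jj^2e^{(K-j)/2}<\infty$. It remains to choose first $K$ and then $R$ large.
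\end{proof}

\section{Proof of main result}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $\beta\le\beta_c$, statement \eqref{eq:main3} follows from Proposition~\ref{prop:local}. Let $\beta>\beta_c$. The stated properties of $\psi$ were obtained after Lemma~\ref{lem:tree}. As explained in Section~\ref{sec:not}, we may work under $\PP_n$.

By Propositions~\ref{prop:half} and~\ref{prop:all}, the variables $M_p^*\mathbf 1_{\{G\text{ typical}\}}$ are tight for every $p>1$. Given $\epsilon>0$, we can therefore choose constants $K_p$ such that
\[
\PP_n[G\text{ typical},\ M_p^*>K_p]\le\epsilon2^{-p}\qquad\text{for all $n$ and all integers $p\ge2$}.
\]
The typical graphs with $M_p^*\le K_p$ for all these $p$ have probability at least $1-\epsilon-o(1)$. Proposition~\ref{prop:profile} applies to every sequence of such graphs, and hence uniformly over them. Since $\epsilon$ is arbitrary, for every real $p$,
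\begin{equation}\label{eq:L2}
\max_xE_x\big[(I_p-E[\psi^p])^2\big]\longrightarrow0\qquad\text{in $\PP_n$-probability}.
\end{equation}
This proves \eqref{eq:main2}.

It remains to replace tightness of $M_p^*$ by a bound that holds a.a.s. Let $p>1$. We have $I_pI_{1-p}=\frac1n\sum_{x,y}\mu(y)(\mu(x)/\mu(y))^p$. For any vertex $o$, two applications of \eqref{eq:tilt} give
\[
\frac1{n^2}\sum_{x,y}M_p(x,y)^p=E_o\Big[\frac{I_pI_{1-p}}{n\mu(o)}\Big]=\frac1n\sum_yE_y[I_pI_{1-p}].
\]
By \eqref{eq:L2}, the right-hand side converges in probability to the constant $E[\psi^p]E[\psi^{1-p}]$. By Markov's inequality there is thus $K=K(d,\beta,p)$ such that a.a.s.\ some vertex is $(p,K)$-good. We use this with $2p$ in place of $p$ and apply Proposition~\ref{prop:all} once more. This gives \eqref{eq:main1} for $p>1$. The case $p<0$ follows from \eqref{eq:sym}, and the case $0\le p\le1$ from Jensen's inequality.
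\end{proof}

\end{document}
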